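# Exact Ground States of Full-RSB Spin Glasses in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Message passing finds approximate ground states of mean-field spin glasses that have no overlap gap. We show that under this hypothesis the *exact* ground state can be found in time $e^{\delta N}$, for every $\delta>0$. The result covers convex Ising mixed $p$-spin models and convex multi-species spherical models, without external field. For the Sherrington–Kirkpatrick model, the hypothesis is full replica symmetry breaking at zero temperature. For spherical models it is an explicit condition on the mixture. The main step is to prove that every near-optimal configuration is joined to the origin by a finely spaced chain of near-maximizers of the TAP energy. The algorithm searches this tree exhaustively.

## 1 Introduction

This paper concerns the exact maximization of random polynomials $H_N$ over the hypercube or a product of spheres. Much is known about the approximate problem. The algorithms of [Sub21, Mon19, AMS21] reach an explicit energy $\mathsf{ALG}$, and Huang and Sellke [HS23b] extended them to multi-species spherical models. Lipschitz algorithms do no better [HS21, HS23a]. When the model has no overlap gap, $\mathsf{ALG}$ equals the ground state energy $\mathsf{OPT}$.

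These results do not locate the maximizer. There are exponentially many far-apart configurations of nearly optimal energy [CHL18], and the algorithms return an arbitrary one. In [HS23b, Remark 3.2] the exact optimizer is computed when a strong external field makes the landscape trivial. In the glassy phase, all exact algorithms we know of take time $e^{cN}$ for a fixed $c>0$.

We show that the exponent can be made arbitrarily small when there is no overlap gap. The reason is geometric. In [HS23b, Section 3.3], branching message passing produces a large ultrametric tree of near-optimal points. We prove a converse: the tree of near-optimal magnetizations reaches *all* near-optimal points. This tree is thin, so it can be searched.

### 1.1 Problem Description

Partition $\{1,\dots,N\}$ into species $I_1,\dots,I_r$ with $|I_s|=\lambda_sN$, and let $s(i)$ be the species of $i$. For $x,y\in\mathbb R^N$ set $R_s(x,y)=\langle x_s,y_s\rangle/(\lambda_sN)$ and $R=(R_s)_{s\le r}$. The Hamiltonian is
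$$H_N(x)=\sum_{k=2}^{\bar k}N^{-(k-1)/2}\sum_{i_1,\dots,i_k}c_{s(i_1),\dots,s(i_k)}\,g_{i_1,\dots,i_k}\,x_{i_1}\cdots x_{i_k},$$
with i.i.d. standard Gaussian $g$ and fixed symmetric coefficients $c\ge0$. Thus $\mathbb E H_N(x)H_N(y)=N\xi(R(x,y))$ for a polynomial $\xi$. Put $\xi^s=\lambda_s^{-1}\partial_s\xi$ and $\mathcal B_N=\{x:R(x,x)\preceq\vec 1\}$.

We maximize $H_N$ over one of two state spaces $\Sigma_N\subset\mathcal B_N$:

- **Ising:** $r=1$ and $\Sigma_N=\{\pm1\}^N$. The SK model is $\xi(x)=x^2/2$.
- **Spherical:** $r\ge 1$ and $\Sigma_N=\{\sigma:R(\sigma,\sigma)=\vec 1\}$.

**Assumption 1.** All quadratic coefficients $c_{s,s'}$ are positive, and $\nabla^2\xi$ is positive definite on $[-1,1]^r$.

Running time counts real arithmetic operations. Objects that do not depend on $N$, such as the functions $\varphi_s(t,\cdot)$ below at finitely many $t$, are regarded as given. Singular value decomposition and separable concave maximization are counted as polynomial-time primitives.

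### 1.2 The No-Overlap-Gap Condition

The ground state energy is described by an increasing path $\Phi:[0,1]\to[0,1]^r$, a function $\gamma$ on $[0,1)$, and terminal conditions $\varphi_s(1,\cdot)$. Let $v_s=(\xi^s\circ\Phi)'$ and $\theta(q)=\langle q,\nabla\xi(q)\rangle-\xi(q)$. Define $\varphi_s$, $\Theta$ and $\mathcal P$ by
$$\partial_t\varphi_s+\frac{v_s}2\Big(\partial_x^2\varphi_s+\gamma\,(\partial_x\varphi_s)^2\Big)=0,\qquad \Theta(t)=\frac12\int_t^1\gamma\,\mathrm d(\theta\circ\Phi),\qquad \mathcal P=\sum_s\lambda_s\varphi_s(0,0)-\Theta(0).$$

*Ising case.* Take $\Phi(t)=t$ and $\varphi(1,x)=|x|$. Let $\gamma$ minimize $\mathcal P$ among non-negative, non-decreasing, integrable functions. By [AC17], the minimum is the limit of $\max H_N/N$.

*Spherical case.* Let $\Phi$ be a pseudo-maximizer in the sense of [HS23b, Definition 2.1], with $\Phi(0)=0$ and $\Phi_s'>0$. This means that $\Phi$ is $C^2$, that $\Phi(1)=\vec1$ and $\langle\lambda,\Phi(t)\rangle=t$, and that with $f_s=\sqrt{\Phi_s'/v_s}$ the function
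$$\gamma=-f_s'/\Phi_s'$$
does not depend on $s$. The PDE is solved by
$$\varphi_s(t,x)=\frac{f_s(t)x^2}2+\frac1{2f_s(1)}+\frac12\int_t^1v_sf_s .$$
Integration by parts gives $\mathcal P=\sum_s\lambda_s\int_0^1\sqrt{\Phi_s'v_s}$. This energy is attained asymptotically by the algorithm of [HS23b, Section 2.4]; see [HS23a] for degenerate $\xi$.

**Assumption 2 (no overlap gap).** $\gamma$ is non-negative and strictly increasing on $[0,1)$. In the spherical case, this is required for some $\Phi$ as above.

We write $\mathsf{OPT}=\mathcal P$. In both cases, the cited results and Gaussian concentration give
$$\mathbb P\Big[\max_{\Sigma_N}H_N\ge(\mathsf{OPT}-\varepsilon)N\Big]\ge1-e^{-c(\varepsilon)N}.\tag{1.1}$$
The matching upper bound follows from Lemma 2.1.

For one spherical species, Assumption 2 holds when $(\xi'')^{-1/2}$ is strictly concave. An example is $\xi(x)=x^2+x^4/20$. If $\xi$ is invariant under permutations of equally sized species, the same criterion applies to $t\mapsto\xi(t,\dots,t)$.

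For the SK model, Assumption 2 is the zero-temperature full-RSB hypothesis used in [AMS21]. We understand that proofs of it were announced in 2026. We have not verified them and keep it as a hypothesis.

Our main results follow. Both assume Assumptions 1 and 2.

**Theorem 1 (Ising).** *For every $\delta>0$ there are $\varepsilon,c>0$ and a deterministic algorithm with running time $O(e^{\delta N})$ such that, with probability at least $1-e^{-cN}$ for large $N$, it lists all $\sigma\in\{\pm1\}^N$ with $H_N(\sigma)\ge\max H_N-\varepsilon N$. In particular it finds the exact ground state.*

**Theorem 2 (Spherical).** *For every $\delta>0$ there are $\varepsilon,c>0$ and a deterministic algorithm with running time $O(e^{\delta N})$ such that, with probability at least $1-e^{-cN}$ for large $N$, it outputs a list of points of $\Sigma_N$ with the following property. Every critical point of $H_N|_{\Sigma_N}$ with $H_N\ge\max H_N-\varepsilon N$ is within distance $\exp(-N^{1/10})$ of the list. In particular the best point of the list has energy at least $\max H_N-\exp(-N^{1/10})$.*

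Earlier rigorous exact algorithms for the SK model include the $2^{\omega N/3}$ algorithm of Williams [Wil05] and branch-and-bound [Mto20]. The recent polynomial-time algorithm of [HCKO26] has additive error of order $\sqrt N\log N$, which does not identify the maximizer.

Some hypothesis like Assumption 2 should be necessary. If $\mathsf{ALG}<\mathsf{OPT}$, Lipschitz algorithms reach $\mathsf{OPT}$ with exponentially small probability [HS21, HS23a], so restarting them takes exponential time.

The proof has two parts. Section 2 proves the structural statement, Theorem 3. Its tools are Guerra's interpolation [Gue03], whose remainder was exploited by Talagrand [Tal06], and the generalized TAP energy with its uniform concentration [Sub24, CPS21]. The same energy guides the algorithm of [JSS25]. The new step is to freeze most of the disorder and interpolate on the set of near-optima that are *not* attached to the tree. On that set the remainder is bounded below, so the set cannot contain the ground state.

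Section 3 gives the algorithm. Near any point, the TAP equations determine a solution up to a subspace of small dimension. We enumerate that subspace, in the spirit of [Kol11, ABS15], and prune using the TAP energy. Section 4 gives a consequence and the remaining questions.

### 1.3 Notations

Write $H=H_N$, $\langle x,y\rangle_N=\langle x,y\rangle/N$ and $\|x\|=\langle x,x\rangle_N^{1/2}$. Nets and separated sets in $\mathbb R^N$ refer to $\|\cdot\|$. The usual Euclidean norm is $|\cdot|$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-cN}$ for large $N$, where $c>0$ may depend on all fixed parameters.

By [HS23a, Proposition 1.13], the following event $\mathcal E$ holds w.o.p.: everywhere on $\mathcal B_N$,
$$|H|\le CN,\qquad\|\nabla H\|\le C,\qquad\|\nabla^2H\|_{\rm op}\le C,\qquad\|\nabla^3H\|_{\rm op}\le CN^{-1/2}.$$

Let $D(x,q)=\xi(x)-\xi(q)-\langle\nabla\xi(q),x-q\rangle$. By Assumption 1, $D(x,q)\ge c_0|x-q|^2$ on $[-1,1]^r$.

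## 2 Every Near-Optimum Lies on the Tree

Fix a small $a>0$. The tree will be followed up to squared radius $1-a$. Until Subsection 3.2, constants $C$ may depend on $a$.

### 2.1 Definition of the TAP Energy

On $[0,1-a]\times\mathbb R$, the function $\varphi_s$ is even in $x$, its derivative $\partial_x^2\varphi_s$ is jointly continuous, and
$$0<\partial_x^2\varphi_s\le1/\alpha,\qquad|\partial_x^3\varphi_s|\le C,\tag{2.1}$$
for some $\alpha=\alpha(a)>0$. In the spherical case this is clear.

In the Ising case, smoothness, convexity and the upper bounds are in [CHL18, Proposition 2] and [AMS21, Section 6]. Also $|x|\le\varphi\le|x|+C$. For strict positivity, differentiate the PDE twice. This gives $\partial_x^2\varphi(t,x)\ge\mathbb E\,\partial_x^2\varphi(t',X_{t'})$ for $t<t'<1$, where $X$ is a non-degenerate diffusion with bounded drift. The function $\partial_x^2\varphi(t',\cdot)$ is non-negative and integrates to $2$, so the expectation is positive.

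Let $V_s(t,\cdot)$ be the Legendre transform of $\varphi_s(t,\cdot)$. It is $\alpha$-strongly convex. Put
$$\varphi_t(x)=\sum_i\varphi_{s(i)}(t,x_i),\qquad V_t(m)=\sum_iV_{s(i)}(t,m_i).$$
In the spherical case $V_s$ is quadratic. In the Ising case it is finite and continuous on $[-1,1]$, and $|\partial_yV(t,y)|\le C/(1-|y|)$. In both cases
$$\langle x,\sigma\rangle\le\varphi_1(x)\quad\text{for all }\sigma\in\Sigma_N,\ x\in\mathbb R^N.\tag{2.2}$$

Let $\mathcal B(t)$ be the convex set of $m$ with $R(m,m)\preceq\Phi(t)$ and $V_t(m)<\infty$. Let $\mathcal S(t)$ be its subset on which $R(m,m)=\Phi(t)$. For $0<t\le1-a$ and $m\in\mathcal B(t)$ define
$$F_t(m)=\frac{H(m)-V_t(m)}N-\Theta(t)+\frac K2\big(\|m\|^2-t\big).$$

The last term vanishes on $\mathcal S(t)$ and serves to convexify $H$. We choose the constant $K$ so that on $\mathcal E$,
$$K>\|\nabla^2H\|_{\rm op}+\partial_y^2V_s(t,y)$$
for all $t\le1-a$, where $y^2\le1-a$ in the Ising case. This is possible by (2.1) and compactness.

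Let $\Delta\le a$ be such that $n=(1-a)/\Delta$ is an integer. A *grid* is a set $\mathcal T=\{0=t_0<\dots<t_J=1\}$.

**Definition.** An *$\varepsilon$-path* to $\sigma\in\Sigma_N$ consists of levels $u_l\in\mathcal T\cap((l-1)\Delta,l\Delta]$ and points $m^l\in\mathcal B(u_l)$, for $1\le l\le n$, such that with $m^0=0$,
$$F_{u_l}(m^l)\ge\mathsf{OPT}-\varepsilon,\qquad\|m^l-m^{l-1}\|\le2\sqrt\Delta,\qquad\|\sigma-m^n\|\le2\sqrt a .$$

**Theorem 3.** *For all $a,\Delta,\varepsilon$ there are a grid $\mathcal T$ and $\varepsilon'>0$ such that w.o.p., every $\sigma\in\Sigma_N$ with $H(\sigma)\ge(\mathsf{OPT}-\varepsilon')N$ has an $\varepsilon$-path.*

### 2.2 Review of Guerra's Interpolation

Given a grid, put $q^j=\Phi(t_j)$, $\zeta_j=\gamma(t_{j-1})$ and
$$\Theta_{\mathcal T}(t_i)=\frac12\sum_{j>i}\zeta_j\big(\theta(q^j)-\theta(q^{j-1})\big).$$
Then $0\le\Theta(t_i)-\Theta_{\mathcal T}(t_i)\le\mathrm{err}(\mathcal T):=\Theta(0)-\Theta_{\mathcal T}(0)$. This error decreases under refinement and tends to $0$ with the mesh.

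Let $z^j\in\mathbb R^N$ be independent centered Gaussian vectors with independent coordinates, of variance $\xi^s(q^j)-\xi^s(q^{j-1})$ on $I_s$. Fix $j_0<j_1$ and put $z=\sum_{j_0<j\le j_1}z^j$.

For a function $G$ of these vectors, set $G_{j_1}=G$ and $G_{j-1}=\zeta_j^{-1}\log\mathbb E_{z^j}e^{\zeta_jG_j}$. When $\zeta_j=0$ this is read as an expectation. Define $\Lambda[G]=G_{j_0}$. The operator $\Lambda$ is monotone and commutes with adding constants.

Since $\zeta_j\le\gamma$ on $[t_{j-1},t_j)$, the PDE and Itô's formula show that $\exp(\zeta_j\varphi_s(t,x+B_t))$ is a supermartingale on this interval, where $B$ is a Brownian motion with variance rate $v_s$. Hence
$$\Lambda\big[\varphi_{t_{j_1}}(x+z)\big]\le\varphi_{t_{j_0}}(x).\tag{2.3}$$

For finite $Y\subset\mathcal B_N$ define
$$\mathrm{cost}(Y)=\inf\sum_{j_0<j<j_1}(\zeta_{j+1}-\zeta_j)\,\mathbb E\iint D\big(R(y,y'),q^j\big)\,\nu_j(\mathrm dy)\,\nu_j(\mathrm dy')\ \ge 0.$$
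The infimum is over all $Y$-valued random variables and all filtrations $(\mathcal F_j)$, and $\nu_j$ is the conditional law of the variable given $\mathcal F_j$.

**Lemma 2.1.** *Let $Y\subset\mathcal B_N$ be finite, with $R(y,y)=q^{j_1}$ for all $y\in Y$. Let $U:Y\to\mathbb R$ and $p\in(0,1]$. Let $X$ be a centered Gaussian process on $Y$, independent of the $z^j$, with*
$$\big|N^{-1}\mathbb E X(y)X(y')-p\,D(R(y,y'),q^{j_0})\big|\le\iota .$$
*For $u\in[0,1]$ put*
$$Z(u)=\mathbb E\,\Lambda\Big[\max_{y\in Y}\big(\sqrt u\,X(y)+\sqrt{p(1-u)}\,\langle z,y\rangle+U(y)\big)\Big].$$
*Then for every $\beta>\zeta_{j_1}$,*
$$Z(u)\le Z(0)-upN\Big(\Theta_{\mathcal T}(t_{j_0})-\Theta_{\mathcal T}(t_{j_1})+\tfrac12\mathrm{cost}(Y)\Big)+\frac{\log|Y|}\beta+\beta\iota N .$$

This is Guerra's bound with its remainder kept. The proof is in Appendix A.

Note that $D(\cdot,0)=\xi$, so for $j_0=0$ we may take $X=\sqrt p\,H$ and $\iota=0$. Letting $\beta\to\infty$ then removes the last two terms. The resulting bound passes to infinite sets by monotone convergence along finite subsets.

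### 2.3 The Tree is Thin

**Proposition 2.2.** *Fix $0<t\le1-a$ and $\varepsilon\in(0,1)$. W.o.p. we have $\max_{\mathcal B(t)}F_t\le\mathsf{OPT}+C\varepsilon$, and for every $\eta>0$, every $\eta$-separated subset of $\{F_t\ge\mathsf{OPT}-\varepsilon\}$ has size at most $\exp(C\varepsilon N/\eta^2)$.*

*Proof.* Let $g\sim\mathcal N(0,I_N)$ be independent of $H$, and set
$$M(H)=\mathbb E_g\max_{m\in\mathcal S(t)}\big(F_t(m)+\sqrt\varepsilon\,\langle g,m\rangle_N\big).$$
Apply Lemma 2.1 from level $0$ to level $t$, with $X=H$ and $U(m)=\sqrt\varepsilon\langle g,m\rangle-V_t(m)$. We have $\langle x,m\rangle-V_t(m)\le\varphi_t(x)$. So (2.3) gives $Z(0)\le\varphi_0(\sqrt\varepsilon g)$. Letting the mesh tend to zero,
$$\mathbb E M(H)\le N^{-1}\mathbb E\,\varphi_0(\sqrt\varepsilon g)-\Theta(0)\le\mathsf{OPT}+C\varepsilon .$$
By Gaussian concentration, $M(H)\le\mathsf{OPT}+C\varepsilon$ w.o.p., with a larger $C$.

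On $\mathcal E$, the maximum defining $M$ is unchanged when $\mathcal S(t)$ is replaced by $\mathcal B(t)$. Indeed, suppose a maximizer over $\mathcal B(t)$ has $R_s(m,m)<\Phi_s(t)$. Choose $i\in I_s$, with $m_i^2\le1-a$ in the Ising case. The coordinate $m_i$ can be moved in both directions. The second derivative of the objective in $m_i$ is positive by the choice of $K$, a contradiction.

Jensen's inequality now gives $\max_{\mathcal B(t)}F_t\le M(H)$. If $P$ is an $\eta$-separated subset of $\{F_t\ge\mathsf{OPT}-\varepsilon\}$, Sudakov's inequality gives
$$M(H)\ge\mathsf{OPT}-\varepsilon+c\,\eta\sqrt{\varepsilon\log|P|/N}.$$
Comparing with the upper bound on $M(H)$ finishes the proof. ∎

### 2.4 Energy of a Barycenter

The next estimate is a version of the uniform TAP upper bound of [Sub24, CPS21]. We prove it in the form we need.

**Proposition 2.3.** *For all $\tau,M>0$ there is $\iota>0$ such that for each $t\in(0,1-a]$ the following holds w.o.p. Let $\nu$ be any probability measure on $\Sigma_N$ with*
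$$\iint|R(\sigma,\sigma')-\Phi(t)|\,\nu(\mathrm d\sigma)\nu(\mathrm d\sigma')\le\iota,$$
*and let $\bar m$ be its barycenter. Then for all $x$ with $\|x\|\le M$,*
$$\int H\,\mathrm d\nu\le H(\bar m)+\varphi_t(x)-\langle x,\bar m\rangle-N\Theta(t)+\tau N .$$

*Proof.* Constants may depend on $M$, but not on $t$. Put $q=\Phi(t)$. Fix a grid that contains $1-a/2$ and has $\mathrm{err}\le\tau/8$, and add $t$ to it. Then $\zeta_J$ does not depend on $t$.

Let $\omega$ be small and $k=\lceil1/\omega\rceil$. Take $\omega$-nets of $\Sigma_N$, of $\mathcal B_N$ and of $\{\|x\|\le M\}$. Each has size at most $\exp(CN\log(1/\omega))$.

Fix $m$ and $x$ in the last two nets, with $|R(m,m)-q|\le C\omega$. Let $Y$ consist of the $\sigma$ in the first net with $|R(\sigma,m)-q|\le C\omega$. Put
$$X(\sigma)=H(\sigma)-H(m)-\langle\nabla H(m),\sigma-m\rangle .$$
The function $N^{-1}\mathbb EX(\sigma)X(\sigma')$ is a polynomial in the overlaps of $\sigma,\sigma',m$. When $R(\sigma,m)=R(\sigma',m)=R(m,m)=q$, direct computation shows it equals $D(R(\sigma,\sigma'),q)$. On $Y$ it therefore equals this quantity up to $C\omega$.

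Apply Lemma 2.1 from level $t$ to level $1$, with $\beta=\omega^{-1/2}$ and $U(\sigma)=\langle x,\sigma\rangle$. By (2.2) and (2.3), for small $\omega$,
$$\mathbb E\max_{Y}\big(X(\sigma)+\langle x,\sigma\rangle\big)\le\varphi_t(x)-N\Theta(t)+\tau N/4.\tag{2.4}$$

Call $(\sigma^1,\dots,\sigma^k)\in Y^k$ *admissible* if $|R(\sigma^i,\sigma^j)-q|\le C\omega$ for all $i\ne j$. Let $W$ be the maximum over admissible tuples of
$$\frac1k\sum_{i\le k}\big(X(\sigma^i)+\langle x,\sigma^i\rangle\big).$$
The bound (2.4) also holds for $\mathbb EW$. Each average has variance at most $C\omega N$, because $D(q,q)=0$. By the Borell–TIS inequality,
$$\mathbb P\big[W>\varphi_t(x)-N\Theta(t)+\tau N/2\big]\le\exp(-c\tau^2N/\omega).$$
For small $\omega$ this survives a union bound over $(m,x)$. We work on the resulting event intersected with $\mathcal E$.

Set $\iota=\omega^4$ and let $\nu$ be as in the statement. By Jensen's inequality,
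$$|R(\bar m,\bar m)-q|\le\iota,\qquad\int|R(\sigma,\bar m)-q|\,\nu(\mathrm d\sigma)\le\iota .$$
Round $\bar m$ and $x$ to their nets. Draw $k$ independent samples from $\nu$ and round them too. By Markov's inequality, they form an admissible tuple with probability at least $1-Ck^2\iota/\omega\ge1-C\omega$.

Now take the expectation over the samples. On $\mathcal E$, the roundings and the inadmissible tuples together contribute at most $C\omega N$. The gradient term vanishes up to the same error, since $\int(\sigma-\bar m)\,\mathrm d\nu=0$. Thus
$$\int H\,\mathrm d\nu-H(\bar m)+\langle x,\bar m\rangle\le\varphi_t(x)-N\Theta(t)+\tau N/2+C\omega N .$$
Taking $\omega$ small completes the proof. ∎

### 2.5 Proof of Theorem 3

Let $\tau$ be small in terms of $a,\Delta,\varepsilon$. Let $M=C/\tau$, and take $\iota\le\tau^2$ from Proposition 2.3. Let $\mathcal T$ be a grid containing $\Delta,2\Delta,\dots,n\Delta$; its mesh will be chosen last. In this subsection $j_0=0$ and $j_1=J$.

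Let $H^0$ be a copy of $H$, and define
$$B=\big\{\sigma\in\Sigma_N:\ H^0(\sigma)\ge(\mathsf{OPT}-\tau)N,\ \ \sigma\text{ has no }\tfrac\varepsilon2\text{-path for }H^0\big\}.$$

**Lemma 2.4.** *There is $c_1>0$, not depending on $\mathcal T$, such that w.o.p. every non-empty finite $Y\subset B$ has $\mathrm{cost}(Y)\ge c_1$.*

*Proof.* Assume that $H^0$ satisfies $\mathcal E$, and satisfies the conclusion of Proposition 2.3 at all $t\in\mathcal T\cap(0,1-a]$. By Assumption 2,
$$\gamma_*=\min_{l\le n}\big(\gamma(l\Delta)-\gamma((l-1)\Delta)\big)>0 .$$
Put $\iota'=\iota/(8n)$ and $c_1=c_0\gamma_*\iota'^2$.

Suppose a $Y$-valued variable $\sigma$ and a filtration witness $\mathrm{cost}(Y)<c_1$. We will build a path to a point of $Y$, which is a contradiction.

The weights $\zeta_{j+1}-\zeta_j=\gamma(t_j)-\gamma(t_{j-1})$ sum to at least $\gamma_*$ over each cell $((l-1)\Delta,l\Delta]$. So each cell contains a level $u_l$ whose conditional law, denoted $\nu^l$, satisfies
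$$\mathbb E\iint|R(y,y')-\Phi(u_l)|\,\nu^l(\mathrm dy)\nu^l(\mathrm dy')\le\iota'.\tag{2.5}$$

Let $\bar m^l$ be the barycenter of $\nu^l$. Put $\bar m^{n+1}=\sigma$ and $u_{n+1}=1$. The sequence $(\bar m^l)$ is a martingale, so (2.5) and Jensen's inequality give
$$\mathbb E\big|\langle\bar m^{l+1},\bar m^l\rangle_N-u_l\big|\le\mathbb E\big|\langle\sigma,\bar m^l\rangle_N-u_l\big|\le\iota'.$$

By Markov's inequality, there is an outcome on which, for every $l\le n$, both the double integral in (2.5) and $|\langle\bar m^{l+1},\bar m^l\rangle_N-u_l|$ are at most $\iota$. Fix this outcome. Then $|R(\bar m^l,\bar m^l)-\Phi(u_l)|\le\iota$, and so
$$\|\bar m^1\|^2\le\Delta+\iota,\qquad\|\bar m^{l+1}-\bar m^l\|^2\le u_{l+1}-u_l+4\iota.\tag{2.6}$$
Here $u_{l+1}-u_l\le2\Delta$ for $l<n$, and $u_{n+1}-u_n\le2a$.

Define $m^l$ by multiplying the species-$s$ part of $\bar m^l$ by
$$(1-\tau)\min\Big\{1,\sqrt{\Phi_s(u_l)/R_s(\bar m^l,\bar m^l)}\Big\}.$$
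Then $m^l\in\mathcal B(u_l)$ and $\|m^l-\bar m^l\|\le2\tau$. For small $\tau$, (2.6) gives the distance conditions of a path to $\sigma$.

It remains to check the energies. Let $x=\nabla V_{u_l}(m^l)$. We have $\|x\|\le M$; in the Ising case this uses $|m^l_i|\le1-\tau$. Each $x_i$ has the sign of $m^l_i$, so
$$\varphi_{u_l}(x)-\langle x,\bar m^l\rangle\le\varphi_{u_l}(x)-\langle x,m^l\rangle=-V_{u_l}(m^l).$$
Since $\nu^l$ is supported on $B$, Proposition 2.3 yields
$$(\mathsf{OPT}-\tau)N\le H^0(\bar m^l)-V_{u_l}(m^l)-N\Theta(u_l)+\tau N .$$
Moreover $H^0(\bar m^l)\le H^0(m^l)+C\tau N$ and $\|m^l\|^2\ge u_l-C\tau$. Hence the TAP energy of $m^l$ for $H^0$ is at least $\mathsf{OPT}-C\tau\ge\mathsf{OPT}-\varepsilon/2$.

So $\sigma$ has an $\frac\varepsilon2$-path for $H^0$. This contradicts $\sigma\in B$. ∎

*Proof of Theorem 3.* Write
$$H=\sqrt{1-p}\,H^0+\sqrt p\,H^1$$
with $H^1$ an independent copy of $H^0$. Choose $p>0$ so small that w.o.p.
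$$\sup_{\mathcal B_N}|H-H^0|\le\tau N/2.\tag{2.7}$$
Then choose $\mathcal T$ with $\mathrm{err}(\mathcal T)\le pc_1/8$. This is allowed because $p$ and $c_1$ do not depend on $\mathcal T$.

Consider
$$Q(H^0)=\Lambda\Big[\max_{\sigma\in\Sigma_N}\big(\sqrt{1-p}\,H^0(\sigma)+\sqrt p\,\langle z,\sigma\rangle\big)\Big].$$
Apply Lemma 2.1 to $X=H^0$, with scale parameter $1$, with $U=0$, and at $u=1-p$. Together with (2.2) and (2.3), it gives
$$\mathbb EQ(H^0)\le N\Big(\sum_s\lambda_s\varphi_s(0,0)-(1-p)\Theta_{\mathcal T}(0)\Big).\tag{2.8}$$
The function $Q$ is $C\sqrt N$-Lipschitz in the Gaussian coefficients of $H^0$. So w.o.p. it exceeds its mean by at most $pc_1N/16$.

Now condition on $H^0$. The set $B$ is then deterministic, and we may assume it is non-empty. Apply Lemma 2.1 on finite subsets of $B$, with $X=\sqrt p\,H^1$, $U=\sqrt{1-p}\,H^0$ and $u=1$. Here $Z(0)\le Q(H^0)$. By Lemma 2.4 and (2.8), w.o.p. over $H^0$,
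$$\mathbb E_{H^1}\sup_BH\le Q(H^0)-pN\Big(\Theta_{\mathcal T}(0)+\frac{c_1}2\Big)\le N\Big(\mathsf{OPT}+\mathrm{err}(\mathcal T)+\frac{pc_1}{16}-\frac{pc_1}2\Big).$$
Concentration in $H^1$ then gives, w.o.p.,
$$\sup_BH\le(\mathsf{OPT}-pc_1/4)N .$$

Set $\varepsilon'=\min(pc_1/8,\tau/2)$, and let $H(\sigma)\ge(\mathsf{OPT}-\varepsilon')N$. Then $\sigma\notin B$. On the other hand $H^0(\sigma)\ge(\mathsf{OPT}-\tau)N$ by (2.7). So $\sigma$ has an $\frac\varepsilon2$-path for $H^0$. By (2.7) again, this is an $\varepsilon$-path for $H$. ∎

## 3 Searching the Tree

We begin with two lemmas on linear equations.

**Lemma 3.1.** *W.o.p. the following holds simultaneously for all $m\in\mathcal B_N$, all index sets $S$, all diagonal matrices $A$ with $\|A\|_{\rm op}\le N$, and all $\kappa\ge N^{-1/5}$. The matrix $(\nabla^2H(m)-A)_{S,S}$ has at most $C\kappa N$ eigenvalues in $[-\kappa,\kappa]$.*

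*Proof.* Fix $m,S,A$ and $\kappa\le 1$. The quadratic coefficients are positive. So the matrix is the sum of an independent symmetric matrix and a GOE matrix with entry variance $c/N$.

The Wegner estimate of [APSSS17] says that a fixed symmetric $k\times k$ matrix plus a GOE matrix of entry variance $1/k$ has in expectation at most $Ck|I|$ eigenvalues in an interval $I$. After rescaling, our matrix has in expectation at most $C\kappa N$ eigenvalues in $[-3\kappa,3\kappa]$.

Let $\chi$ be $1/\kappa$-Lipschitz with $1_{[-2\kappa,2\kappa]}\le\chi\le1_{[-3\kappa,3\kappa]}$. Condition on the independent summand. Then $\mathrm{Tr}\,\chi$ is $C/\kappa$-Lipschitz in the standard Gaussians defining the GOE matrix. It exceeds its conditional mean by $\kappa N$ with probability at most $\exp(-c\kappa^4N^2)\le\exp(-cN^{6/5})$.

Take a union bound over $S$, over dyadic $\kappa$, and over $1/N$-nets of $m$ and of the entries of $A$. There are $\exp(CN\log N)$ choices. On $\mathcal E$, rounding to the nets moves each eigenvalue by $O(1/N)$. ∎

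**Lemma 3.2.** *Suppose the $N\times N$ matrix $M$ has at most $k$ singular values below $\kappa$. Let $P$ be an orthogonal projection of corank $k'$, let $y\in\mathbb R^N$, and let $0<\rho\le\eta$. One can list $(C\eta/\rho)^{k+k'}$ points, in polynomial time per point, such that every $d$ with*
$$\|d\|\le2\eta,\qquad\|P(Md-y)\|\le e$$
*is within $\rho+e/\kappa$ of the list.*

*Proof.* By interlacing, the right singular vectors of $PM$ with singular value below $\kappa$ span a space $E$ of dimension at most $k+k'$. The second inequality determines the component of $d$ in $E^\perp$ up to $e/\kappa$. Use a lattice $\rho$-net of the $2\eta$-ball of $E$ for the other component. ∎

### 3.1 Stage I: Following the Tree

We work on $\mathcal E$ and on the event of Lemma 3.1. Let $G(m)=H(m)+K|m|^2/2$ and $b=\nabla G$. On $\mathcal B_N$ we have $0\preceq\nabla^2G\preceq2K$. For $w\in\mathcal B_N$ define
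$$T_t(w)=\operatorname*{argmax}_{m\in\mathcal B(t)}\big(\langle b(w),m\rangle-V_t(m)\big).$$
For every $m^\circ\in\mathcal B(t)$,
$$F_t(T_t(w))\ge F_t(m^\circ)-K\|w-m^\circ\|^2+\frac\alpha2\|T_t(w)-m^\circ\|^2.\tag{3.1}$$

To see this, let $\ell$ be $F_t$ with $G$ replaced by its tangent plane at $w$. Then $F_t\ge\ell$ and $\ell(m^\circ)\ge F_t(m^\circ)-K\|w-m^\circ\|^2$. Finally, $\ell$ is $\alpha$-strongly concave and is maximized at $T_t(w)$.

Let $\eta>0$ be small in terms of $a$. Constants $C$ below do not depend on $\eta$. Put $\delta_\eta=\eta^{1/8}\log(1/\eta)$.

**Lemma 3.3.** *Fix $0<t\le1-a$, and suppose $\max F_t\le\mathsf{OPT}+C\eta^3$. Given $m\in\mathcal B_N$, one can list $\exp(C\delta_\eta N)$ points of $\mathcal B(t)$, in time $\exp(C\delta_\eta N)$, with the following property. For every $m^\circ\in\mathcal B(t)$ with $\|m^\circ-m\|\le2\eta$ and $F_t(m^\circ)\ge\mathsf{OPT}-\eta^3$, some listed point $m'$ satisfies*
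$$\|m'-m^\circ\|\le\eta/2,\qquad F_t(m')\ge\mathsf{OPT}-\eta^{9/4}.$$

*Proof.* **An approximate fixed point equation.** Taking $w=m^\circ$ in (3.1) gives $\|T_t(m^\circ)-m^\circ\|\le C\eta^{3/2}$. By the KKT conditions there are multipliers $\mu_s\ge0$ such that
$$T_t(m^\circ)_i=\pi_{s,\mu_s}\big(b(m^\circ)_i\big)\quad(i\in I_s),\qquad\pi_{s,\mu}(h)=\operatorname*{argmax}_y\Big(hy-V_s(t,y)-\frac{\mu y^2}2\Big).$$

Explicitly, $\pi_{s,\mu}(h)=\partial_x\varphi_s(t,x)$, where $x$ solves $x+\mu\,\partial_x\varphi_s(t,x)=h$. So by (2.1), uniformly in $\mu\ge0$,
$$0\le\pi'\le1/\alpha,\qquad|\pi''|\le C,\qquad|\partial_\mu\pi|\le|\pi|/\alpha\le|h|/\alpha^2 .$$

If $\mu_s>0$, the constraint for species $s$ is tight. Since $|\pi_{s,\mu}(h)|\le|h|/\mu$, this forces $\mu_s\le C/\sqrt{\Phi_s(t)}$. We enumerate the multipliers on a grid of spacing $\eta^{3/2}$, which has $O_N(1)$ points. For the correct choice, write $\pi$ for the resulting coordinatewise map. Then
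$$\|m^\circ-\pi(b(m^\circ))\|\le C\eta^{3/2}.$$

**Linearization.** Put $d=m^\circ-m$ and $W=\nabla^2G(m)$. Then $\|b(m^\circ)-b(m)\|\le C\eta$ and $\|b(m^\circ)-b(m)-Wd\|\le C\eta^2$.

The set $S=\{i:|b(m^\circ)_i-b(m)_i|>\sqrt\eta\}$ has at most $C\eta N$ elements. We enumerate all sets of this size, at cost $\exp(C\eta\log(1/\eta)N)$.

Let $P$ project onto the coordinates outside $S$. Let $A$ be the diagonal matrix with entries $\pi'(b(m)_i)$, and let $M=I-AW$. Taylor expansion of $\pi$ outside $S$ gives
$$\big\|P\big(Md-[\pi(b(m))-m]\big)\big\|\le C\eta^{3/2}.\tag{3.2}$$

**Small singular values.** Let $\kappa=\eta^{1/4}$ and $L=\{i:A_{ii}\ge\sqrt\kappa\}$. Suppose $|Mv|\le\kappa|v|$.

The rows outside $L$ give $|v_{L^c}|\le C\sqrt\kappa\,|v|$, so $|v_L|\ge|v|/2$. Dividing each row in $L$ by $A_{ii}$ gives
$$\big|(A_{L,L}^{-1}-W_{L,L})\,v_L\big|\le C\sqrt\kappa\,|v_L| .$$
By Lemma 3.1, any subspace of such vectors $v$ has dimension at most $C\sqrt\kappa N$. So $M$ has at most $C\eta^{1/8}N$ singular values below $\kappa$.

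**The list.** Apply Lemma 3.2 to (3.2) with $\rho=\eta^{5/4}$. Add $m$ to each resulting point and project onto the convex set $\mathcal B_N$. This produces $\exp(C\delta_\eta N)$ points $w$, one of which satisfies $\|w-m^\circ\|\le C\eta^{5/4}$.

Output the points $T_t(w)$. For the good $w$, (3.1) and the upper bound on $F_t$ give
$$\|T_t(w)-m^\circ\|\le C\eta^{5/4},\qquad F_t(T_t(w))\ge\mathsf{OPT}-C\eta^{5/2}.$$
For small $\eta$ these imply the claim. ∎

We now define the first stage. Choose $\Delta\le\eta^2/4$, and take $\mathcal T$ and $\varepsilon'$ from Theorem 3 with $\varepsilon=\eta^3$. Start from $\mathcal L_0=\{0\}$. For $l=1,\dots,n$, and for each $t\in\mathcal T\cap((l-1)\Delta,l\Delta]$, do the following.

1. Apply Lemma 3.3 at level $t$ to every $m\in\mathcal L_{l-1}$.
2. Discard the points with $F_t<\mathsf{OPT}-\eta^{9/4}$.
3. Keep a maximal $\eta/2$-separated subset of the remaining points.

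Let $\mathcal L_l$ be the union over $t$ of the points kept.

**Proposition 3.4.** *W.o.p., Stage I takes time $\exp(C\delta_\eta N)$, and every $\sigma\in\Sigma_N$ with $H(\sigma)\ge(\mathsf{OPT}-\varepsilon')N$ is within $3\sqrt a$ of $\mathcal L_n$.*

*Proof.* Apply Proposition 2.2 at the finitely many levels of $\mathcal T\cap(0,1-a]$. With tolerance $\eta^3$, it supplies the hypothesis of Lemma 3.3. With tolerance $\eta^{9/4}$, it gives
$$|\mathcal L_l|\le|\mathcal T|\exp(C\eta^{1/4}N)\quad\text{for every }l.$$
So the list sizes do not compound from one level to the next, and the time bound follows.

Let $(m^l)$ be an $\eta^3$-path to $\sigma$. We claim that $m^l$ is within $\eta$ of $\mathcal L_l$. This holds for $l=0$. If it holds for $l-1$, then $m^l$ is within $\eta+2\sqrt\Delta\le2\eta$ of $\mathcal L_{l-1}$. At level $t=u_l$, Lemma 3.3 produces a point within $\eta/2$ of $m^l$ that survives step 2. By maximality, some point kept in step 3 is within $\eta/2$ of it. This proves the claim.

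Finally, $\sigma$ is within $2\sqrt a+\eta\le3\sqrt a$ of $\mathcal L_n$. ∎

### 3.2 Stage II: From the Tree to the Exact Optimum

Given $\delta$, we first choose $a$ small, and then $\eta$ small in terms of $a$ and $\delta$. The algorithm aborts if it exceeds its time budget.

By (1.1), w.o.p. every $\sigma$ with $H(\sigma)\ge\max H-\varepsilon'N/2$ has energy at least $(\mathsf{OPT}-\varepsilon')N$. So Proposition 3.4 applies to it. We prove both theorems with $\varepsilon=\varepsilon'/2$.

*Proof of Theorem 1.* If $\|\sigma-m\|\le3\sqrt a$, then $\sigma$ and $\operatorname{sign}(m)$ differ in at most $9aN$ coordinates. For each $m\in\mathcal L_n$, evaluate $H$ on this Hamming ball. The ball has at most $\exp(C_0a\log(1/a)N)$ points, with $C_0$ absolute. Return all configurations within $\varepsilon N$ of the best value found. ∎

*Proof of Theorem 2.* In this proof, constants do not depend on $a$. Project $\mathcal L_n$ onto $\Sigma_N$. Each relevant critical point is then within $6\sqrt a$ of the list. We show how to halve this distance repeatedly.

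Let $m\in\Sigma_N$, and let $\sigma=m+d$ be a critical point with $\|d\|\le\rho$. Let $A(x)$ be the diagonal matrix with entry $R_s(\nabla H(x),x)$ on $I_s$. Criticality says that $\nabla H(\sigma)=A(\sigma)\sigma$. On $\mathcal E$ we have $\|A(\sigma)-A(m)\|_{\rm op}\le C\rho$.

Let $P$ project orthogonally to the $r$ species components of $m$. Then $PA(\sigma)m=0$, and Taylor expansion gives
$$\big\|P\big[(\nabla^2H(m)-A(m))\,d+\nabla H(m)\big]\big\|\le C\rho^2 .$$

Apply Lemmas 3.1 and 3.2 with $\kappa=\max(8C\rho,N^{-1/5})$ and net resolution $\rho/8$. They produce $\exp(C'\kappa N)$ points, one of which is within $\rho/4$ of $\sigma$. After projection onto $\Sigma_N$, it is within $\rho/2$.

Repeat this $\lceil N^{1/6}\rceil$ times on every point of the list, with $\rho=6\sqrt a\,2^{-j}$ in round $j\ge0$. The list grows by a total factor of at most
$$\exp\big(C\sqrt a\,N+CN^{4/5+1/6}\big),$$
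which is at most $e^{\delta N/4}$ for small $a$ and large $N$. The final error is at most $2^{-N^{1/6}}$ in $\|\cdot\|$. This gives the stated distance and energy bounds, since a global maximizer is a critical point. ∎

## 4 Extensions

The algorithm lists all near-optima, so it also handles low positive temperatures.

**Corollary 4.1.** *In the setting of Theorem 1, for every $\delta>0$ there is $\beta_0$ such that for all $\beta\ge\beta_0$ the following can be done w.o.p. in time $O(e^{\delta N})$: compute $\sum_\sigma e^{\beta H(\sigma)}$ to relative error $e^{-N}$, and sample the Gibbs measure to total variation error $e^{-N}$.*

*Proof.* The unlisted configurations have Gibbs mass at most $2^Ne^{-\beta\varepsilon N}$. Take $\beta_0=2/\varepsilon$. ∎

Our results have three limitations.

- Convexity of $\xi$ gives the sign of the remainder in Lemma 2.1. Non-convex models, such as bipartite ones, are not covered.
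- With an external field the tree is rooted away from the origin. One would also need to show that this root is unique.
- We obtain no explicit rate. We expect time $\exp(N^{1-c})$ to suffice, but do not prove it.

## Appendix A: Proof of Lemma 2.1

This is the computation of [Gue03, Tal06], with an arbitrary finite state space.

Replace the maximum in $Z(u)$ by $G=\beta^{-1}\log\sum_{y}\exp(\beta\,\cdot)$, and call the result $Z_\beta(u)$. Then
$$Z(u)\le Z_\beta(u)\le Z(u)+\beta^{-1}\log|Y| .$$

Tilt the law of $X$ and the $z^j$ by the density $\prod_je^{\zeta_j(G_j-G_{j-1})}$. Given these variables, draw $\sigma\in Y$ from the Gibbs measure associated with $G$. Let $\mathcal F_j$ be generated by $X$ and $z^{j_0+1},\dots,z^j$, and let $\nu_j$ be the conditional law of $\sigma$ given $\mathcal F_j$. Then $\nu_j(y)$ is the derivative of $G_j$ with respect to the energy of $y$.

For this proof only, set $\zeta_{j_0}=0$ and $\zeta_{j_1+1}=\beta$. Gaussian integration by parts gives
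$$Z_\beta'(u)=\frac\beta2\,\mathbb E\,C_{j_1}(\sigma,\sigma)-\frac12\sum_{j=j_0}^{j_1}(\zeta_{j+1}-\zeta_j)\,\mathbb E\iint C_j\,\mathrm d\nu_j\,\mathrm d\nu_j .$$
The displayed expectations are under the tilted law, and $C_j$ is the deterministic kernel
$$C_j(y,y')=\operatorname{Cov}(X(y),X(y'))-pN\big\langle\nabla\xi(q^j)-\nabla\xi(q^{j_0}),R(y,y')\big\rangle,$$
with the covariance taken under the original law.

We have $D(x,q)=\xi(x)-\langle\nabla\xi(q),x\rangle+\theta(q)$. So, up to an error $\iota N$,
$$C_j(y,y')=pN\big[D(R(y,y'),q^j)-\theta(q^j)+\theta(q^{j_0})\big].$$
Also $D(R(\sigma,\sigma),q^{j_1})=0$. The weights $\zeta_{j+1}-\zeta_j$ are non-negative and sum to $\beta$. Summation by parts gives
$$Z_\beta'(u)\le-\frac{pN}2\Big[\sum_{j_0<j\le j_1}\zeta_j\big(\theta(q^j)-\theta(q^{j-1})\big)+\sum_{j=j_0}^{j_1}(\zeta_{j+1}-\zeta_j)\,\mathbb E\iint D(R,q^j)\,\mathrm d\nu_j\,\mathrm d\nu_j\Big]+\beta\iota N .$$
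The first sum equals $2(\Theta_{\mathcal T}(t_{j_0})-\Theta_{\mathcal T}(t_{j_1}))$. Since $D\ge0$, the second sum is at least $\mathrm{cost}(Y)$. Integrating over $[0,u]$ proves the lemma. ∎
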